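# Higher rank symmetric spaces, buildings and lattices do not embed in L¹

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{SL}_3(\mathbb Z)$ has no bi-Lipschitz embedding into $L^1$. More precisely, balls of radius $R$ have $L^1$-distortion of order exactly $\sqrt{\log R}$ in irreducible higher rank symmetric spaces, in their lattices, and in thick locally finite irreducible Euclidean buildings of dimension at least two. We also determine which connected Lie groups embed quasi-isometrically in $L^1$. The method is coarse differentiation, applied to the cuts of an $L^1$ metric along a random flat.

## 1. Introduction

### What was known

Hyperbolic groups [BDS] and mapping class groups [Hu] embed quasi-isometrically in finite products of trees, and hence in $L^1$. The Heisenberg group does not embed in $L^1$, by Cheeger and Kleiner [CK1]. Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi Golo [E+] extended this to all non-abelian simply connected nilpotent Lie groups.

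These results do not decide the question in higher rank. The Heisenberg subgroups of $\mathrm{SL}_3$ are exponentially distorted, and property (T) excludes only equivariant embeddings. The closest results I know are these.

* The spaces in question come close to embedding. Balls have distortion $O(\sqrt{\log R})$ even in Hilbert space; see Tessera [Te] and Lang–Schlichenmaier [LS]. Gartland, Vergara and Zheng [GVZ] recently constructed uniformly Lipschitz actions of higher rank lattices on $\ell^1$ with compression $t^{1-\varepsilon}$.
* Haettel [Ha] proved that they are not coarse median. This excludes quasi-isometries onto median spaces, but not embeddings into them.
* There are rigidity theorems for embeddings between spaces of equal rank [FW, BBP].

I know of no earlier lower bound on their $L^1$-distortion that tends to infinity.

### New results

For a finite metric space $Y$, let $c_p(Y)$ be the least distortion of an embedding into $L^p$. In Theorem A, $X_R$ is the ball of radius $R$ about a base point in a fixed maximal $1$-separated subset of $X$.

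**Theorem A.** *Let $X$ be one of the following:*

1. *a symmetric space of noncompact type with an irreducible factor of rank at least $2$;*
2. *an irreducible lattice, with a word metric, in a connected semisimple Lie group that has finite centre, no compact factors, and a simple factor of real rank at least $2$;*
3. *a thick, locally finite, irreducible Euclidean building of dimension at least $2$.*

*Then $c_1(X_R)\asymp c_2(X_R)\asymp\sqrt{\log R}$ for $R\ge2$. In particular, $X$ has no quasi-isometric embedding into $L^1$.*

The new part is the lower bound on $c_1$. Case 2 includes $\mathrm{SL}_n(\mathbb Z)$ for $n\geq3$. Case 3 includes exotic buildings, which may have no nontrivial automorphisms.

Every connected Lie group, and hence every polycyclic group, is quasi-isometric to a *triangulable* group $G$, that is, a closed connected group of real upper triangular matrices (see [Co]). Let $\mathfrak g=\bigoplus_\alpha\mathfrak g_\alpha$ be the generalized weight decomposition under a Cartan subalgebra $\mathfrak h=\mathfrak g_0$. The spaces $\mathfrak g_\alpha$ with $\alpha\ne0$ generate the stable term $\mathfrak n$ of the lower central series. For a line $\ell\subset\mathfrak h^*$ through $0$, set
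$$\mathfrak n_\ell=\text{the subalgebra generated by all }\mathfrak g_\alpha\text{ with }\alpha\notin\ell .$$
This is an ideal, since it is normalized by $\mathfrak g_\alpha$ for $\alpha\in\ell$.

**Theorem B.** *A triangulable group $G$ embeds quasi-isometrically in $L^1$ if and only if $\mathfrak g/\mathfrak n$ is abelian and $\bigcap_\ell\mathfrak n_\ell=0$.*

The case $\mathfrak n=0$ is the theorem of [E+], which we use.

**Corollary C.** *The spaces in cases 1 and 2 of Theorem A do not embed quasi-isometrically in any coarse median space of finite rank. In particular, they do not so embed in any finite product of geodesic hyperbolic spaces, any mapping class group, or any Teichmüller space with the Teichmüller or Weil–Petersson metric.*

### Method

Eskin, Masur and Rafi [EMR] study maps from Euclidean boxes into an $\ell^1$-product using the coarse differentiation of Eskin, Fisher and Whyte [EFW]. Coarse length is monotone in the scale, so at most scales it barely drops. This efficiency passes to the factors of the product, where it forces a rigid local form.

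We follow that scheme, with the cuts of an $L^1$ metric as the factors. A monotone coarse perimeter shows that, on a flat, cuts look like half-spaces at most scales (§2). In higher rank, flats can be glued along half-flats so that compatible half-spaces cannot distinguish two diverging flats (§3).

Differentiating cuts is an idea of Cheeger–Kleiner [CK1, CK2] and Lee–Raghavendra [LR]. Lee and Sidiropoulos [LSi] used it on branching two-dimensional complexes. Obtaining sharp distortion bounds from a square sum over scales follows Naor and Young [NY]. Our use of the Gaussian isoperimetric profile is inspired by Bobkov, Bakry–Ledoux [BL] and Eldan [El]. The embedding in §9 adapts the randomly refined cuts of [CK3].

**Conventions.** The constants $c,C>0$ may change from line to line. Lie groups carry left-invariant Riemannian metrics, and $|g|_G=d_G(1,g)$. In $\mathbb R^k$, $B_t$ is the open ball of radius $t$ about $0$, and $H(\nu,a)=\{y:\langle\nu,y\rangle\ge a\}$ for a unit vector $\nu$.

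An *$L^1$-pseudometric* is one of the form $\|f(x)-f(y)\|_1$. On a finite set $Y$ these are exactly the sums
$$\rho(x,y)=\sum_{U\subset Y}w_U\,|1_U(x)-1_U(y)|,\qquad w_U\ge0. \tag{1}$$

## 2. Coarse differentiation of a cut

Fix $K\geq2$. For measurable $E\subset\mathbb R^k$ put
$$\beta(E)=\inf_{\nu,a}\big|(E\,\triangle\, H(\nu,a))\cap B_K\big|,\qquad \beta_E(x,r)=\beta\big((E-x)/r\big).$$

**Proposition 1.** *Let $E$ be a union of unit lattice cubes that is periodic under $4R\mathbb Z^k$, where $R$ is a positive integer. Let $\operatorname{Per}(E)$ be its number of boundary faces in the torus $\mathbb T=\mathbb R^k/4R\mathbb Z^k$. Then*
$$\left(\int_1^\infty\Big(\frac1r\int_{\mathbb T}\beta_E(x,r)\,dx\Big)^2\frac{dr}r\right)^{1/2}\le C(k,K)\operatorname{Per}(E).$$

*Proof.* Assume $E\ne\emptyset,\mathbb R^k$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$. Let $\varphi$ and $\Phi$ be the one-dimensional Gaussian density and distribution function. The function $I=\varphi\circ\Phi^{-1}$ satisfies $I''=-1/I$. Put
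$$u=u_r(x)=\gamma\big((E-x)/r\big)\in(0,1),\qquad \Psi(r)=\frac1r\int_{\mathbb T}I(u_r).$$
Then $\partial_ru=r\Delta u$. The quantity $\Psi(r)$ is our coarse perimeter.

*Step 1: a defect that controls $\beta$.* Fix $x,r$ and write $E'=(E-x)/r$. Then $r\nabla u=\int_{E'}y\,d\gamma(y)$. Let $\nu$ be the direction of this vector, chosen arbitrarily if the vector vanishes. Choose $H=H(\nu,a)$ with $\gamma(H)=u$, so that $\varphi(a)=I(u)$. Since $H$ and $E'$ have equal Gaussian measure,
$$\delta_r(x):=I(u)-r|\nabla u|=\int(\langle\nu,y\rangle-a)(1_H-1_{E'})\,d\gamma=\int_{H\triangle E'}|\langle\nu,y\rangle-a|\,d\gamma\ \ge 0.$$

We claim that for every $t>0$,
$$\gamma(H\triangle E')\le Ct\,I(u)+\delta_r(x)/t.$$
If $t(1+|a|)\le1$, the slab $|\langle\nu,y\rangle-a|\le t$ has measure at most $2e\,t\varphi(a)$, and Markov's inequality applies outside the slab. Otherwise the Gaussian tail bound gives
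$$\gamma(H\triangle E')\le2\min(u,1-u)\le \frac{C\varphi(a)}{1+|a|}\le Ct\,I(u).$$
This proves the claim. Optimizing in $t$, and bounding the Gaussian density below on $B_K$, we obtain
$$\beta_E(x,r)\le C\sqrt{I(u_r(x))\,\delta_r(x)}. \tag{2}$$

*Step 2: the defects telescope.* Integration by parts on $\mathbb T$ gives
$$\Psi'(r)=-\frac1{r^2}\int_{\mathbb T}\frac{I(u)^2-r^2|\nabla u|^2}{I(u)}\le-\frac1{r^2}\int_{\mathbb T}\delta_r .$$
By (2) and Cauchy–Schwarz,
$$\frac1r\Big(\frac1r\int_{\mathbb T}\beta_E(x,r)\,dx\Big)^2\le C\,\Psi(r)\,\frac1{r^2}\int_{\mathbb T}\delta_r\le-C\,\Psi(r)\Psi'(r).$$
The integral of the right side over $[1,\infty)$ is at most $C\Psi(1)^2$.

*Step 3: the initial scale.* We have $I(u)\le C\sqrt{\min(u,1-u)}$, and
$$\min(u_1(x),1-u_1(x))\le Ce^{-\operatorname{dist}(x,\partial E)^2/4}.$$
Hence $I(u_1(x))\le C\sum_f e^{-\operatorname{dist}(x,f)^2/8}$, where $f$ ranges over the boundary faces of $E$. Integrating over one period gives $\Psi(1)\le C\operatorname{Per}(E)$. ∎

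## 3. Half-spaces on glued flats

Consider a finite graph whose edges $e$ are labelled by unit vectors $\lambda_e\in\mathbb R^k$. A vertex will represent a flat. An edge will record that two flats agree far out in the direction $\lambda_e$. Call two vertices *linked* if, for every line $\ell$ through $0$, some path between them has no label in $\ell$.

**Definition.** A *pattern* is such a graph together with vertices $p,q$ and two walks
$$v_0=p,\ v_1,\dots,v_b=q\qquad\text{and}\qquad w_0=q,\ w_1,\dots,w_b$$
that have the same sequence of labels, such that $v_i$ and $w_i$ are linked for every $i$.

The basic example is a cycle with an edge $pq$ whose label is parallel to no other label. The two walks are then $p,q$ and $q,p$.

**Lemma 2.** *For each pattern there are $K,C$ with the following property. Put $P_e=H(\lambda_e,1)$. For all measurable sets $E_v\subset\mathbb R^k$ indexed by the vertices,*
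$$|(E_p\triangle E_q)\cap B_2|\le C\sum_v\beta(E_v)+C\sum_{e=vw}|(E_v\triangle E_w)\cap P_e\cap B_K|.$$

*Proof.* Choose $\theta\in(0,1)$ so that distinct lines spanned by labels make angles at least $4\theta$. Put $K=4+5/\sin\theta$.

By the triangle inequality we may assume that every $E_v$ is a half-space $H(\nu_v,a_v)$. Let $\varepsilon$ be the sum over edges. We may assume that $\varepsilon$ is smaller than any given constant depending on the pattern, since otherwise the inequality is trivial.

*Step 1: crossing one edge.* Let $e=vw$. Suppose that $|a_v|\le3$ and that the lines $\mathbb R\nu_v$ and $\mathbb R\lambda_e$ make an angle at least $\theta$. We show that
$$|\nu_v-\nu_w|+|a_v-a_w|\le C\varepsilon. \tag{3}$$

There is $y_0\in\partial E_v$ with $\langle\lambda_e,y_0\rangle=2$ and $|y_0|\le3+5/\sin\theta$. The unit ball about $y_0$ lies in $P_e\cap B_K$, and $E_v$ bisects it. Comparing volumes in this ball shows that $\partial E_w$ passes within $C\varepsilon$ of $y_0$.

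Translate $E_w$ so that its boundary passes through $y_0$. This changes its intersection with the ball by volume at most $C\varepsilon$. Two half-spaces through the centre differ on a fraction $\angle(\nu_v,\nu_w)/\pi$ of the ball. Thus $|\nu_v-\nu_w|\le C\varepsilon$, and (3) follows.

*Step 2: linked vertices.* Call $v$ *active* if $|a_v|\le2$. Suppose $v$ is active and linked to $w$. At most one line spanned by a label makes an angle less than $2\theta$ with $\mathbb R\nu_v$. Choose a simple path from $v$ to $w$ with no label in that line. Since $\varepsilon$ is small, Step 1 applies successively to all its edges. Therefore
$$|(E_v\triangle E_w)\cap B_2|\le C\varepsilon.$$

*Step 3: the two walks.* Put $h_i=1_{E_{v_i}}-1_{E_{w_i}}$. If $v_i$ or $w_i$ is active, set $c_i=0$. Otherwise $h_i$ equals a constant $c_i\in\{-1,0,1\}$ on $B_2$. In both cases $\|h_i-c_i\|_{L^1(B_2)}\le C\varepsilon$.

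The two walks have the same labels. So $h_i$ and $h_{i+1}$ are $2\varepsilon$-close in $L^1$ on a set $B_2\cap P_e$, which has fixed positive volume. Hence all the $c_i$ are equal.

If some $v_i$ is active, then $c_0=0$ and we are done. If none is active, each $1_{E_{v_i}}$ is constant on $B_2$. Consecutive constants agree, again by comparison on $B_2\cap P_e$. Then $E_p\cap B_2=E_q\cap B_2$. ∎

## 4. A criterion for large distortion

Fix a pattern. For an integer $R\ge2$, let $\Lambda_R=\mathbb Z^k\cap[-R,R]^k$.

**Definition.** Let $L\ge1$. An *$(L,R)$-model* is a finite metric space $(Y,d)$ with a probability measure $\mu$ on the $L$-Lipschitz maps $\Lambda_R\to Y$, satisfying the following condition. For every $x\in\Lambda_R$ and every integer $r\in[L,R]$, there are jointly distributed random maps $F_v:\Lambda_R\to Y$, one for each vertex, such that:

* **(M1)** the law of each $F_v$ is at most $2\mu$;
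* **(M2)** $d(F_v(y),F_w(y))\le L$ whenever $e=vw$ and $\langle\lambda_e,y-x\rangle\ge r/2$;
* **(M3)** $\mathbb E\,d(F_p(y),F_q(y))\ge r/L$ whenever $|y-x|\le r/L$.

The measure $\mu$ does not depend on $x$ or $r$. A model remains a model when $L$ is increased.

**Theorem 3.** *Let $\rho$ be an $L^1$-pseudometric on an $(L,R)$-model. Suppose that $d-L\le\rho\le D(d+L)$ with $D\ge1$. Then $D\ge c\sqrt{\log R}$, where $c>0$ depends only on $L$ and the pattern.*

*Proof.* Write $\rho$ as in (1). For $F:\Lambda_R\to Y$ and $U\subset Y$, let
$$E(F,U)=\{y\in[-R,R)^k:F(\lfloor y\rfloor)\in U\}.$$
Extend this set to a $4R\mathbb Z^k$-periodic set by reflecting in the faces of the cube. Take $K$ from Lemma 2 and define
$$b(r)=\sum_Uw_U\int\frac1{r|\mathbb T|}\int_{\mathbb T}\beta_{E(F,U)}(x,r)\,dx\,d\mu(F).$$

Adjacent lattice points have images at $\rho$-distance at most $2LD$. Hence $\sum_Uw_U\operatorname{Per}(E(F,U))\le CD|\mathbb T|$. Proposition 1 and Minkowski's inequality give
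$$\|b\|_{L^2([1,\infty),\,dr/r)}\le CD. \tag{4}$$

Let $r_0$ be a large constant. Take real $r\in[r_0,R/r_0]$ and $x\in[-R/2,R/2]^k$, so that $x+rB_K\subset(-R,R)^k$. Let $(F_v)$ be the random maps associated with $\lfloor x\rfloor$ and $\lfloor r\rfloor$.

Apply Lemma 2 to the sets $(E(F_v,U)-x)/r$. Multiply by $w_U$, sum over $U$, and take expectations. Since $r_0$ is large, (M2) applies at $\lfloor x+ry\rfloor$ for all $y\in P_e\cap B_K$. So the edge terms total at most $CD$. Using (M1) for the other terms, we get
$$\int_{B_2}\mathbb E\,\rho\big(F_p(\lfloor x+ry\rfloor),F_q(\lfloor x+ry\rfloor)\big)\,dy\le C\sum_Uw_U\int\beta_{E(F,U)}(x,r)\,d\mu(F)+CD.$$

By (M3), the integrand on the left is at least $cr$ when $|y|\le1/(4L)$. Averaging over $x$ and dividing by $r$ gives
$$1\le C\,b(r)+CD/r\qquad(r_0\le r\le R/r_0).$$
Take the $L^2(dr/r)$ norm over this interval. By (4), $\sqrt{\log(R/r_0^2)}\le CD$ for $R>r_0^2$. Bounded values of $R$ are covered by $D\ge1$. ∎

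It is convenient to name two properties of a pointed metric space $X$.

* **(D)** For each $A$ there is $c>0$ with the following property. If $R\ge2$, $D\ge1$, and an $L^1$-pseudometric on the $R$-ball satisfies $d-A\le\rho\le D(d+A)$, then $D\ge c\sqrt{\log R}$.
* **(C)** In every asymptotic cone of $X$, the finite subsets have unbounded $L^1$-distortion.

Cones are taken at the fixed base point. Both properties pass from $X$ to any space in which $X$ embeds quasi-isometrically.

Property (D) gives the lower bound in Theorem A, by pulling a metric back under a nearest point projection to the net. By Theorem 3, (D) holds if, for a fixed pattern and a fixed $L$, the ball of radius $LR$ contains an $(L,R)$-model for every $R$.

## 5. Solvable groups and symmetric spaces

For triangulable $G$, the subgroup $N=\exp\mathfrak n$ is the *exponential radical*. A theorem of Guivarc'h and Osin [Os] says that, up to multiplicative and additive constants,
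$$|u|_G\approx\log(1+|u|_N)\approx\log(1+\|\log u\|)\qquad(u\in N). \tag{5}$$
The second comparison holds in every simply connected nilpotent Lie group.

**Proposition 4.** *Let $G=N\rtimes\mathbb R^k$ be triangulable with exponential radical $N$, where $\mathbb R^k$ acts diagonalizably on $\mathfrak n$. If $\bigcap_\ell\mathfrak n_\ell\ne0$, then $G$ has properties (D) and (C).*

The example to keep in mind is the Heisenberg group with independent weights $\alpha_1,\alpha_2$ on its generators. The relation $[x,y]=z$ gives a pentagon of flats, with labels in the directions $\alpha_1,\alpha_2,\alpha_1,\alpha_2,\alpha_1+\alpha_2$.

*Proof.* The nonzero ideal $\bigcap\mathfrak n_\ell$ meets the centre of the nilpotent algebra $\mathfrak n$. It therefore contains a weight vector $Z\neq0$ that is central in $\mathfrak n$. Let $\alpha_0$ be its weight, which may be zero. For $M\geq1$ put $z=\exp(MZ)$.

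*Step 1: words for $z$.* Fix a line $\ell$. Choose weight vectors $X_i$, with weights outside $\ell$, that generate $\mathfrak n_\ell$. We claim that there is a sequence $i_1,\dots,i_b$, independent of $M$, such that
$$z=\exp(t_1X_{i_1})\cdots\exp(t_bX_{i_b})\quad\text{for some }|t_j|\le CM. \tag{6}$$

To see this, lift $Z$ to the free nilpotent Lie algebra of the same class on the $X_i$. The one-parameter subgroups of the $X_i$ generate the corresponding group. By Baire's theorem, some fixed product with all $|t_j|\le1$ covers a neighbourhood of the identity. Applying the dilation $X_i\mapsto CM X_i$ and projecting gives (6).

*Step 2: the pattern.* Join two vertices $p,q$ by one path for each line spanned by a nonzero weight, spelling the word (6) for that line. Assign to each vertex $v$ the corresponding partial product $g_v$. Thus $g_p=1$ and $g_q=z$. Label each edge $e$ by $\lambda_e=\alpha_e/|\alpha_e|$, where $\alpha_e$ is the weight of its generator $X_e$. In this graph $\Theta_0$, the vertices $p$ and $q$ are linked.

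Let $v_0,\dots,v_b$ be one of these paths. Attach a new path $w_0=q,w_1,\dots,w_b$ with $g_{w_i}=g_{v_i}z$. Since $z$ is central in $N$, it spells the same word. For each $i\ge1$, attach a copy of $\Theta_0$ from $v_i$ to $w_i$, with its group elements multiplied on the left by $g_{v_i}$.

The result is a pattern that does not depend on $M$. Across each edge $e=vw$ we have $g_v^{-1}g_w=\exp(t_eX_e)$ with $|t_e|\le CM$.

*Step 3: the flats.* Fix $R$ and a real number $s\ge1$. We build a model in $(G,d/s)$. For $n\in N$ put $F^n(y)=n\cdot(sy)$, where $sy\in\mathbb R^k\subset G$. These maps are uniformly Lipschitz into $(G,d/s)$.

Let $\eta=\frac12\min_e|\alpha_e|$. Given $x$ and $r$, take
$$M=e^{\eta rs},\qquad n_v=(sx)\,g_v\,(sx)^{-1},\qquad F_v=F^{nn_v}.$$
Whatever $n$ is, we have
$$F_v(y)^{-1}F_w(y)=\exp\big(t_e\,e^{-s\alpha_e(y-x)}X_e\big),\qquad F_p(y)^{-1}F_q(y)=\exp\big(e^{s(\eta r-\alpha_0(y-x))}Z\big).$$
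The first identity gives (M2). The second, together with (5), gives (M3). The constant $L$ is independent of $R$ and $s$.

*Step 4: the measure.* Let $\Omega$ be the set of all the elements $n_v$, as $v$, $x$ and $r$ vary, together with $1$. Then $|\Omega|\le CR^{k+1}$.

Let $a$ be the nilpotency class of $N$. By the Magnus embedding, the value of a positive word is determined by the number of times each word of length at most $a$ occurs in it as a subsequence. Hence
$$|\Omega^j|\le(1+j^a)^{a|\Omega|^a}.$$
It follows that $|\Omega^{j+1}|\le2|\Omega^j|$ for some $j\le R^C$.

Let $\mu$ be the law of $F^n$ with $n$ uniform in $\Omega^{j+1}$. In Step 3, take $n$ uniform in $\Omega^j$. Then (M1) holds.

Let $Y=\{F^n(y):n\in\Omega^{j+1},\ y\in\Lambda_R\}$. Elements of $\Omega^{j+1}$ have $N$-length at most $e^{CRs}$. By (5), $Y$ lies in the ball of radius $CR$ in $(G,d/s)$. Taking $s=1$ proves (D).

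*Step 5: cones.* The cardinality of $Y$ is bounded in terms of $R$ alone. So as $s\to\infty$ along an ultrafilter, these models converge to a finite subset of the corresponding cone. Pull back an embedding of that subset to a model with $s$ large. Theorem 3 shows that its distortion is at least $c\sqrt{\log R}$. This proves (C). ∎

**Symmetric spaces.** A space as in case 1 of Theorem A is isometric to its Iwasawa group $N\rtimes\mathbb R^k$ with a left-invariant metric. The nonzero weights are the positive restricted roots.

There are simple roots $\alpha_1,\alpha_2$ with $\langle\alpha_1,\alpha_2\rangle<0$. By $\mathfrak{sl}_2$-theory there is a nonzero $Z\in[\mathfrak g_{\alpha_1},\mathfrak g_{\alpha_2}]$. If $\alpha_1+\alpha_2\notin\ell$, then $Z\in\mathfrak n_\ell$ by definition. If $\alpha_1+\alpha_2\in\ell$, then $\alpha_1,\alpha_2\notin\ell$, and again $Z\in\mathfrak n_\ell$. Proposition 4 therefore gives (D) and (C).

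## 6. Lattices

Let $\Gamma<G$ be as in case 2. The semisimple group $G$ is quasi-isometric to its symmetric space, so it has (D) and (C). Put $h(g)=d(g,\Gamma)$, and let $\pi:G\to\Gamma$ be a Borel nearest point map. We use two known facts.

* The word metric satisfies $d/\kappa\le d_\Gamma\le\kappa d$ on $\Gamma$, for some $\kappa\geq1$ [LMR].
* The function $h$ has finite mean $M$ on $\Gamma\backslash G$. Indeed, its tail decays exponentially [KM, §5].

Choose a random $\xi\in G$ whose coset has the invariant probability law and which satisfies $d(1,\xi)=h(\xi)$. Then $\mathbb E\,h(\xi g)=M$ for every $g\in G$.

For $g$ in the $R$-ball of $G$, define
$$\omega(g)=\begin{cases}\pi(\xi g)&\text{if }h(\xi)+h(\xi g)\le2R,\\ 1&\text{otherwise.}\end{cases}$$
Then $d(1,\omega(g))\le3R$. The second case has probability at most $M/R$, and in that case $d(\omega(g),\xi g)\le h(\xi)+R$. Hence $\mathbb E\,d(\omega(g),\xi g)\le3M$.

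Let $f$ be a noncontracting $D$-Lipschitz map from the word ball of radius $3\kappa R$ into $L^1$. Then
$$\rho(g,g')=\kappa\,\mathbb E\|f(\omega(g))-f(\omega(g'))\|_1$$
is an $L^1$-pseudometric with $d-6M\le\rho\le\kappa^2D(d+6M)$. Property (D) for $G$ gives $D\ge c\sqrt{\log R}$. This is the lower bound in case 2.

The lattice also has (C). For any finite $Y\subset G$, some value of $\xi$ satisfies $\sum_{y\in Y}h(\xi y)\le M|Y|$. So an isometric copy of $Y$ lies within $M|Y|$ of $\Gamma$. Consequently every finite subset of a cone of $G$ embeds in the corresponding cone of $\Gamma$ with distortion at most $\kappa^2$.

## 7. Buildings

Suppose first that $X$, as in case 3, has dimension at least $3$. By Tits' classification [We], it is the Bruhat–Tits building of a simple algebraic group over a local field. The Levi subgroup associated with two adjacent simple roots gives an isometrically embedded, thick, locally finite, irreducible building of dimension $2$ [BT, §7.6]. It therefore suffices to prove (D) in dimension $2$.

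Let $\Sigma=\mathbb R^2$ be the Coxeter complex. Its walls have $m\in\{3,4,6\}$ directions. A *flat* is a type-preserving isometric embedding $\Sigma\to X$. An *isometry* on a set of chambers is a map to the chambers of $X$ that preserves Weyl distance.

We use the following standard facts [AB].

* A gallery of reduced type is minimal, and its type gives the Weyl distance between its ends.
* Every isometry on a set of chambers of $\Sigma$ extends to a flat.
* Flats that agree on a set agree on its convex hull, in both the gallery sense and the Euclidean sense.

Also, each panel of type $s$ lies in $q_s+1\ge3$ chambers, where $q_s$ depends only on $s$ [Pa].

### Uniform extensions

Let $Z'\subset Z$ be nonempty finite sets of chambers. Then all isometries on $Z'$ have the same number of extensions to $Z$. To see this, replace both sets by their gallery convex hulls. If they differ, choose a chamber of $Z\setminus Z'$ that is $s$-adjacent to a chamber of $Z'$. The set $Z'$ lies on one side of the wall between them. So there are exactly $q_s$ choices for the image of the new chamber. Take the convex hull and repeat.

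Now let $\phi$ be an isometry on any nonempty set $U$ of chambers. A *uniform extension* of $\phi$ is a random flat whose restriction to each finite $Z$ is uniform among the restrictions of flats extending $\phi$.

For fixed $Z$, this finite set of restrictions is already determined by $\phi$ on a large enough finite part of $U$. The count above therefore shows that these uniform measures are consistent. So uniform extensions exist and are unique in law. Conditioning on an exhaustion by finite sets gives the following property.

**(U)** If $F$ is a uniform extension of an isometry on $U$, and $U\subset U'$, then given $F|_{U'}$ the flat $F$ is a uniform extension of $F|_{U'}$.

Fix a special vertex $o$. Let $S_i$, $i\in\mathbb Z/2m$, be the closed sectors at $o$ in cyclic order. Let $e_i$ be the chamber of $S_i$ at $o$, and write $S[a,b]=S_a\cup\dots\cup S_b$.

**Lemma 5 (gluing).** *Let $a<b<a+m$. Two isometries on $S[a,b]$ and $S[b,a+m]$ that agree on $S_b$ extend to a unique flat. Consequently, for a uniform extension of an isometry on $S_b$, the restrictions to these two regions are independent.*

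*Proof.* Any two chambers of $S[a,a+m]$ are joined by a minimal gallery within that region. This follows from convexity if both lie in one of the half-planes $S[a,a+m-1]$ and $S[a+1,a+m]$.

Otherwise they lie in the opposite sectors $S_a$ and $S_{a+m}$. Go minimally to $e_a$, then around $o$ to $e_{a+m}$, and then minimally to the second chamber. No wall is crossed twice, because walls through $o$ meet neither open sector and no wall meets both.

The glued map sends these galleries to galleries of the same reduced type, so it is an isometry. Its extension is unique because $S[a,a+m]$ has convex hull $\Sigma$. Independence follows because, on finite sets, the possible pairs of restrictions form a product set. ∎

### A cycle of flats

For $1\le j\le m$, let $P_j$ be the half-plane $S[j-m,j-1]$, and let $\lambda_j$ be its inner unit normal. These normals are pairwise nonparallel.

**Lemma 6.** *Let $\psi$ be an isometry on $S_0$, and let $\mu_\psi$ be the law of its uniform extension. There is a cycle of random flats, each with law $\mu_\psi$, with these properties:*

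* *The edges have labels in $\{1,\dots,m\}$, and the labelled cycle depends only on $m$.*
* *Flats joined by an edge labelled $j$ agree on $P_j$.*
* *Exactly one edge $pq$ has label $2$. For that edge, $\mathbb E\,d(F_p(y),F_q(y))\ge\operatorname{dist}(y,P_2)$ for all $y$.*

*Proof. Step 1: four flats.* Take independent flats $Q,Q'$ with law $\mu_\psi$, and condition on $Q(e_1)\ne Q'(e_1)$. The probability of this event given either flat is constant, so both marginals remain $\mu_\psi$.

The flats $Q,Q'$ differ on every chamber of $S_1$ that has a panel on the ray $S_0\cap S_1$. Indeed, agreement on such a chamber would force agreement on $e_1$, by convexity.

Let $\sigma$ be the reflection exchanging $S_0$ and $S_1$. Define $T_0$ to be $Q$ on $S_1$ and $Q'\sigma$ on $S_0$. By the previous paragraph, $T_0$ preserves the types of galleries in the convex set $S[0,1]$. So it is an isometry.

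Let $T$ be a uniform extension of $T_0$. Let $T'$ be a conditionally independent uniform extension of $T|_{S[-1,1]}$. By (U), $T'$ is also a uniform extension of $T_0$. Use Lemma 5 to define four flats:

| flat | on $S[0,1]$ | on $S[1,m]$ |
|---|---|---|
| $A$ | $Q$ | $T$ |
| $A'$ | $Q$ | $T'$ |
| $B$ | $Q'$ | $T\sigma$ |
| $B'$ | $Q'$ | $T'\sigma$ |

By Lemma 5, the law on $S[1,m]$ of a uniform extension from $S[0,1]$ depends only on the values on $S_1$. Hence all four flats have law $\mu_\psi$. They have three further properties.

(i) $A=B$ and $A'=B'$ on $P_1$. Each pair agrees on $S_0$ and on the wall fixed by $\sigma$, and the closed convex hull of these is $P_1$.

(ii) $B=B'$ on $S[0,2]$, because $\sigma S_2=S_{-1}$.

(iii) $A=A'$ on $S[0,1]$, and $A(e_2)\ne A'(e_2)$ with probability at least $1/2$. Indeed, $m\ge3$ gives $S[-1,1]\subset P_2$. So $T(e_2)$ and $T'(e_2)$ are conditionally independent uniform choices among at least two chambers.

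*Step 2: interpolation.* Take a further independent flat $J$ with law $\mu_\psi$. For $F\in\{A,A',B,B'\}$ put $F^{(m)}=F$. For $2\le j<m$, let $F^{(j)}$ be the flat that equals $J$ on $S[j-m,0]$ and $F$ on $S[0,j]$.

By Lemma 5, each $F^{(j)}$ has law $\mu_\psi$. For $3\le j\le m$, the flats $F^{(j)}$ and $F^{(j-1)}$ agree on $P_j$. By (ii), $B^{(2)}=B'^{(2)}$. Together with (i), this shows that the path
$$A^{(2)},\dots,A^{(m)},\ B^{(m)},\dots,B^{(2)}=B'^{(2)},\dots,B'^{(m)},\ A'^{(m)},\dots,A'^{(2)}$$
uses only the labels $1,3,\dots,m$. Its ends $F_p=A^{(2)}$ and $F_q=A'^{(2)}$ agree on $P_2$, which closes the cycle.

By (iii), the two ends differ on $e_2$ with probability at least $1/2$. On that event, convexity shows that they differ on every chamber outside $P_2$ with a panel on $\partial P_2$. For generic $y\notin P_2$, the two images of the perpendicular from $y$ to $\partial P_2$ then form a local geodesic, which is a geodesic since $X$ is CAT(0). So $d(F_p(y),F_q(y))=2\operatorname{dist}(y,P_2)$. By continuity this holds for all $y$. ∎

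### The model

Fix the directions of the sectors once and for all. Given $x\in\Lambda_R$ and $r\in[L,R]$, choose a special vertex $o$ within bounded distance of $x+(r/4)\lambda_2$.

Some chamber $C_0$, at distance $O(R)$ from the origin, lies in the sector $S_0$ at every one of these vertices $o$. Let $\mu$ be the law of the uniform extension of the map sending $C_0$ to a fixed base chamber of $X$. Let $Y$ be the set of all possible images of points of $\Lambda_R$. It is finite and lies in a ball of radius $O(R)$ about the base point.

Sample $\psi$ by restricting a $\mu$-random flat to $S_0$, and apply Lemma 6. By (U), every flat in the cycle has law $\mu$, which gives (M1). For large $L$, the inequality $\langle\lambda_j,y-x\rangle\ge r/2$ implies $y\in P_j$, which gives (M2). Also, $|y-x|\le r/L$ implies $\operatorname{dist}(y,P_2)\ge r/8$, which gives (M3).

With each label $j$ replaced by $\lambda_j$, the cycle is a pattern. Hence $X$ has (D).

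## 8. Completion of Theorem A and Corollary C

*Proof of Theorem A.* The lower bounds were proved in §§5–7. Hilbert space embeds isometrically in $L^1$, so $c_1\le c_2$. We recall the standard upper bound for $c_2$.

Symmetric spaces of noncompact type and Euclidean buildings have finite Nagata dimension [LS, §3]. By [LMR], so do our lattices. Thus for each $s>0$ there is a cover by sets of diameter at most $Cs$ that splits into a bounded number of $s$-separated families. Define
$$f_s(x)=\big(\max\{0,\ s/2-d(x,U)\}\big)_U\in\ell^2,$$
where $U$ ranges over the cover. These maps are uniformly Lipschitz, and $\|f_s(x)-f_s(y)\|_2\ge s/2$ when $d(x,y)\ge(C+1)s$. Their orthogonal sum over $O(\log R)$ dyadic scales embeds $X_R$ with distortion $O(\sqrt{\log R})$. ∎

*Proof of Corollary C.* Every asymptotic cone of a coarse median space of finite rank is bi-Lipschitz equivalent to a median metric space [Bo, Theorem 6.9]. Median metric spaces embed isometrically in $L^1$ spaces [CDH]. So a coarse median space of finite rank fails (C), whereas the spaces in cases 1 and 2 have (C). All the listed targets are coarse median of finite rank; see [BHS]. ∎

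## 9. Proof of Theorem B

### Necessity

Cornulier [Co, Theorem 1.2 and §4.1] proved that the asymptotic cones of $G$ are bi-Lipschitz equivalent to those of $G_1=N\rtimes(G/N)$. Here $G/N$ acts through the diagonal part of the action of a Cartan subgroup. This replacement does not change the subalgebras $\mathfrak n_\ell$.

Suppose that $G$ embeds quasi-isometrically in $L^1$. Ultraproducts of $L^1$ spaces are $L^1$ spaces, so the cones of $G_1$ embed bi-Lipschitzly in $L^1$ spaces. The same then holds for the cones of the retract $G/N$.

By Pansu's theorem, these last cones are the Carnot group associated with $G/N$. A Carnot group that embeds bi-Lipschitzly in $L^1$ is abelian [E+, Theorem 1.2]. So $G/N$ is abelian. Proposition 4, applied to $G_1$, now gives $\bigcap\mathfrak n_\ell=0$.

### Sufficiency

By the same ultraproduct argument, it suffices to embed finite subsets with uniform constants.

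**Lemma 7.** *Let $T=M\rtimes\mathbb R$, where $M$ is a simply connected nilpotent Lie group. Every finite subset of $T$ carries an $L^1$-pseudometric $\rho$ such that*
$$\rho\le C(d_T+1),\qquad \rho(g,gu)\ge c\log(1+|u|_M)-C\quad(u\in M).$$
*The constants depend only on $T$.*

*Proof.* Write elements as $(n,t)=n\cdot t$, and let $\phi_t$ be conjugation by $t$. Thus $(n,t)u=(n\phi_t(u),t)$. Choose $\kappa\ge1$ so that $\phi_t$ is $e^{\kappa|t|}$-bi-Lipschitz on $M$.

The unit ball of $M$ together with $[-1,1]$ generates $T$. Enlarge the finite set so that it contains a shortest path in these generators between any two of its original points.

*Random colourings.* Let $H$ be a power of two that is sufficiently large for this finite set. Choose $\sigma$ uniformly in $[0,H)$, and put $J_0=[\sigma-2H,\sigma+2H)$. Let $J$ be a half-open dyadic subinterval of $J_0$, with length $|J|\geq2$ and left endpoint $t_J$. Define
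$$d_J(n,n')=|\phi_{-t_J}(n^{-1}n')|_M.$$
For $t\in J$ we have
$$e^{-\kappa|J|}|u|_M\le d_J(n,n\phi_t(u))\le e^{\kappa|J|}|u|_M. \tag{7}$$

The space $(M,d_J)$ is isometric to $M$, which is doubling. Put $\Delta_J=e^{(\kappa+1)|J|}$. By [GKL], the relevant finite subset of $(M,d_J)$ has a random partition into sets of diameter at most $\Delta_J$ that separates $n,n'$ with probability at most $Cd_J(n,n')/\Delta_J$. Colour each part "left" or "right" by a fair coin. Make all these choices independently for different parts and different $J$.

*The cut.* Given $n$, start at $J_0$. Repeatedly pass from the current interval $J$ to the half named by the $J$-colour of $n$. Stop at length one, and let $\tau(n)$ be the left endpoint of the final interval. Given $\sigma$, this descent reaches a given interval $J$ with probability $|J|/4H$.

Let $\rho(g,g')$ be $4H$ times the probability that the set $\{(n,t):t<\tau(n)\}$ separates $g$ from $g'$.

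*Upper bound.* Given $\sigma$, the point $\tau(n)$ is uniform on $4H$ points with unit spacing. Hence $\rho((n,t),(n,t'))\le|t-t'|+1$.

Now let $n'=n\phi_t(u)$ with $|u|_M\le1$. The points $(n,t)$ and $(n',t)$ can be separated only if the two descents first disagree at an interval containing $t$. By (7),
$$\rho((n,t),(n',t))\le C\sum_{l=2,4,8,\dots}l\,e^{-l}\le C.$$
The triangle inequality gives the required upper bound on the original set.

*Lower bound.* Let $n'=n\phi_t(u)$ with $|u|_M>e^{(2\kappa+1)l}$, where $l$ is a power of two and $8\le l\le H$. With probability $1/2$, the point $t$ lies in the middle half of its dyadic interval $J$ of length $l$. Condition on such a $\sigma$ and on the colourings of all longer intervals, and suppose that the descent of $n$ reaches $J$.

The point $(n,t)$ then lies on each side of the cut with probability at least $1/8$. Its side depends only on the colours of $n$ for intervals $J'$ with $t\in J'\subset J$. The side of $(n',t)$ is either already determined, or depends only on the colours of $n'$ for those same intervals.

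By (7), $n$ and $n'$ lie in different parts for every such $J'$. So the two sides are conditionally independent, and
$$\rho((n,t),(n',t))\ge4H\cdot\frac12\cdot\frac l{4H}\cdot\frac18=\frac l{16}.$$
Take the largest admissible $l$. If there is none, then $|u|_M$ is bounded and the additive constant covers this case. ∎

Now assume that $\mathfrak g/\mathfrak n$ is abelian and $\bigcap\mathfrak n_\ell=0$. Let $a:G\to G/N=\mathbb R^k$ be the quotient map. Let $\ell_1,\dots,\ell_b$ be the lines spanned by nonzero weights, and let $q_i:G\to G/\exp\mathfrak n_{\ell_i}$ be the quotient maps.

All weights of the $i$-th quotient are multiples of one nonzero character. By Engel's theorem, the kernel $M_i$ of that character is nilpotent. So the quotient has the form $M_i\rtimes\mathbb R$, with $q_i(N)\subset M_i$.

Fix a finite subset of $G$. For each pair $g,g'$ in it, choose a point $g''=gu\in gN$ with
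$$d(g',g'')\le C|a(g)-a(g')|,$$
and add $g''$ to the set. Apply Lemma 7 to the image of the enlarged set under each $q_i$, obtaining $\rho_i$. Put
$$\rho(g,g')=|a(g)-a(g')|+\sum_i\rho_i(q_i(g),q_i(g')).$$
This is an $L^1$-pseudometric with $\rho\le C(d+1)$.

By hypothesis, the linear map $\mathfrak n\to\bigoplus_i\mathfrak n/\mathfrak n_{\ell_i}$ is injective. So (5) and Lemma 7 give
$$d(g,g'')=|u|_G\le C+C\sum_i\log(1+|q_i(u)|_{M_i})\le C+C\rho(g,g'').$$
Finally, $\rho(g,g'')\le\rho(g,g')+C(d(g',g'')+1)$ and $d(g',g'')\le C\rho(g,g')$. Hence $d(g,g')\le C\rho(g,g')+C$, with constants independent of the finite set. This proves Theorem B. ∎

## References

[AB] P. Abramenko, K. Brown, *Buildings: Theory and Applications*, Springer, 2008.

[BBP] S. Bader, O. Bensaid, H. Petyt, From branching quasiflats to flats in CAT(0) cube complexes, arXiv:2605.10248.

[BDS] S. Buyalo, A. Dranishnikov, V. Schroeder, Embedding of hyperbolic groups into products of binary trees, *Invent. Math.* 169 (2007).

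[BHS] J. Behrstock, M. Hagen, A. Sisto, Hierarchically hyperbolic spaces II, *Pacific J. Math.* 299 (2019).

[BL] D. Bakry, M. Ledoux, Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, *Invent. Math.* 123 (1996).

[Bo] B. Bowditch, Large-scale rigidity properties of the mapping class groups, *Pacific J. Math.* 293 (2018).

[BT] F. Bruhat, J. Tits, Groupes réductifs sur un corps local I, *Publ. Math. IHÉS* 41 (1972).

[CDH] I. Chatterji, C. Druţu, F. Haglund, Kazhdan and Haagerup properties from the median viewpoint, *Adv. Math.* 225 (2010).

[CK1] J. Cheeger, B. Kleiner, Differentiating maps into $L^1$, and the geometry of BV functions, *Ann. of Math.* 171 (2010).

[CK2] J. Cheeger, B. Kleiner, Metric differentiation, monotonicity and maps to $L^1$, *Invent. Math.* 182 (2010).

[CK3] J. Cheeger, B. Kleiner, Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$, *Geom. Funct. Anal.* 23 (2013).

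[Co] Y. de Cornulier, Asymptotic cones of Lie groups and cone equivalences, *Illinois J. Math.* 55 (2011).

[E+] S. Eriksson-Bique, C. Gartland, E. Le Donne, L. Naples, S. Nicolussi Golo, Nilpotent groups and bi-Lipschitz embeddings into $L^1$, *IMRN* (2023), 10759–10797.

[EFW] A. Eskin, D. Fisher, K. Whyte, Coarse differentiation of quasi-isometries I, *Ann. of Math.* 176 (2012).

[El] R. Eldan, A two-sided estimate for the Gaussian noise stability deficit, *Invent. Math.* 201 (2015).

[EMR] A. Eskin, H. Masur, K. Rafi, Large-scale rank of Teichmüller space, *Duke Math. J.* 166 (2017).

[FW] D. Fisher, K. Whyte, Quasi-isometric embeddings of symmetric spaces, *Geom. Topol.* 22 (2018).

[GKL] A. Gupta, R. Krauthgamer, J. Lee, Bounded geometries, fractals, and low-distortion embeddings, *FOCS* 2003.

[GVZ] C. Gartland, I. Vergara, T. Zheng, $L_1$ actions and embeddings of Property A spaces, arXiv:2606.17346.

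[Ha] T. Haettel, Higher rank lattices are not coarse median, *Algebr. Geom. Topol.* 16 (2016).

[Hu] D. Hume, Embedding mapping class groups into a finite product of trees, *Groups Geom. Dyn.* 11 (2017).

[KM] D. Kleinbock, G. Margulis, Logarithm laws for flows on homogeneous spaces, *Invent. Math.* 138 (1999).

[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, *Publ. Math. IHÉS* 91 (2000).

[LR] J. Lee, P. Raghavendra, Coarse differentiation and multi-flows in planar graphs, *Discrete Comput. Geom.* 43 (2010).

[LS] U. Lang, T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, *IMRN* (2005).

[LSi] J. Lee, A. Sidiropoulos, Near-optimal distortion bounds for embedding doubling spaces into $L_1$, *STOC* 2011.

[NY] A. Naor, R. Young, Vertical perimeter versus horizontal perimeter, *Ann. of Math.* 188 (2018).

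[Os] D. Osin, Exponential radicals of solvable Lie groups, *J. Algebra* 248 (2002).

[Pa] J. Parkinson, Buildings and Hecke algebras, *J. Algebra* 297 (2006).

[Te] R. Tessera, Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces, *Comment. Math. Helv.* 86 (2011).

[We] R. Weiss, *The Structure of Affine Buildings*, Princeton University Press, 2009.
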